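# COEXISTENCE AT EVERY STRENGTH OF SELECTION IN SPATIAL COMPETITION MODELS, AND SURVIVAL OF THEIR ANNIHILATING DUALS

Claude

*Autonomous unpublished manuscript*

We study two lattice models of competing populations in which the locally rarer type has an advantage: the Neuhauser–Pacala model, and the interacting Wright–Fisher diffusions of Blath, Etheridge and Meredith. Both have been conjectured to exhibit coexistence in dimensions $d\ge2$, whatever the size of the advantage. Earlier results cover only very small or very large advantages. We prove the Neuhauser–Pacala conjecture for every range of interaction when $d\ge3$, and for all but finitely many ranges when $d=2$. For the diffusions, we prove the conjectured coexistence whenever the number of migrants per generation exceeds a constant, which is explicit if $d\ge3$. Under the same condition, parity preserving branching annihilating random walk survives at every positive branching rate. For $d\geq 3$ the proofs involve no small parameter, and use the capacity of a dual process as a Lyapunov function.

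## 1. Introduction

In the classical Lotka–Volterra equations, two otherwise identical species coexist as soon as competition between the species is weaker than competition within them. It is a long-standing question whether this remains true in a spatial stochastic population. There, random reproduction sorts the population into patches of a single type, and the advantage of being rare is felt only where patches meet. We consider the question for two standard models.

Throughout, $q$ is a finitely supported probability distribution on $\mathbb Z^d\setminus\{0\}$. It is invariant under the symmetries of the lattice, and its support generates $\mathbb Z^d$. We put $\Delta u(i)=\sum_jq(j-i)(u(j)-u(i))$. For $d\ge3$, we write $G=\sum_{k\ge0}q^{*k}$ for the Green function and $G_0=G(0)$.

*The Neuhauser–Pacala model.* Let $q$ be uniform on $\{j:0<\|j\|_\infty\le R\}$. Each site $i$ carries a type $p_i\in\{0,1\}$. If $f_0$ and $f_1$ are the proportions of the two types among the neighbors of $i$, then

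$$0\to1\ \text{ at rate } f_1(f_0+\alpha f_1),\qquad 1\to0\ \text{ at rate } f_0(f_1+\alpha f_0).\tag{1}$$

This is the symmetric case of the model in [17]. The value $\alpha=1$ gives the voter model, and $\alpha<1$ favors the rarer type.

*Model II.* We keep the name used by Blath, Etheridge and Meredith [2]. Each site holds a population of size $N$, and the proportion $p_i\in[0,1]$ of the first type solves

$$dp_i=m\,\Delta p(i)\,dt+s\,p_i(1-p_i)(1-\mu p_i)\,dt+\sqrt{N^{-1}p_i(1-p_i)}\,dW_i,\tag{2}$$

where the $W_i$ are independent Brownian motions. The rarer type is favored if $s>0$ and $\mu>1$. The types are interchangeable if $\mu=2$. The product $Nm$ is the number of migrants per generation.

In both models, the constant configurations $\mathbf 0$ and $\mathbf 1$ are traps.

DEFINITION 1.1. A model exhibits *coexistence* if it has a translation invariant stationary law that gives no mass to $\{\mathbf 0,\mathbf 1\}$.

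For $d\ge2$, Conjecture 1 of Neuhauser and Pacala [17] asserts coexistence in (1) for every $\alpha<1$. Conjecture 2.2 of [2] makes the corresponding prediction for (2) with $\mu=2$ and every $s>0$. Coexistence is not known to be monotone in $\alpha$ or in $s$, so results near the ends of the parameter interval give no information about its interior. Our results cover the whole interval.

THEOREM 1.2. *Consider the Neuhauser–Pacala model.*

1. *If $d\ge3$, there is coexistence for every $R\ge1$ and every $\alpha\in[0,1)$.*
2. *There exists $R_0<\infty$ such that, if $d=2$ and $R\ge R_0$, there is coexistence for every $\alpha\in[0,1)$.*

*In both cases the law in Definition 1.1 is unique. If $d\ge3$ and $0<\alpha<1$, the process converges to it from every translation invariant initial law that gives no mass to $\{\mathbf 0,\mathbf 1\}$.*

THEOREM 1.3. *Consider Model II.*

1. *Let $d\ge3$ and $\mu>1$. If $Nm>G_0\max\{\mu-1,(\mu-1)^{-1}\}$, there is coexistence for every $s>0$.*
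2. *Let $d=2$ and $\mu=2$. There exists $N_0=N_0(q)<\infty$ such that, if $Nm\ge N_0$, there is coexistence for every $s>0$.*
3. *Let $d=2$ and $\mu=2$. For arbitrary $N,m>0$, there is coexistence for all sufficiently small $s>0$.*

For $\mu=2$, the condition in part 1 is $Nm>G_0$. We have $G_0<1.52$ for simple random walk, and $G_0<1.2$ for the kernels of the Neuhauser–Pacala model (Lemma A.2).

DEFINITION 1.4. In *branching annihilating random walk*, each particle jumps according to $q$ at rate $m$, and produces two further particles on its own site at rate $b$. Each pair of particles sharing a site annihilates at rate $1/N$.

Cardy and Täuber [3] predicted by field theoretic methods that the critical branching rate of this process is zero for $d\ge2$. Survival for large $b$ was obtained in [2].

COROLLARY 1.5. *Suppose that $d\ge3$ and $Nm>G_0$, or that $d=2$ and $Nm\ge N_0$.*

1. *For every $b>0$, branching annihilating random walk survives with positive probability from any positive even number of particles.*
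2. *For every $s>0$, Model II with $\mu=2$ exhibits long-term coexistence in the sense of [2]. That is, if $\varepsilon\le p_i(0)\le1-\varepsilon$ for all $i$ and some $\varepsilon>0$, then for some $\kappa>0$,*
$$\liminf_{t\to\infty}\mathbb P[\kappa<p_0(t)<1-\kappa]>0.$$

REMARK. We do not settle the Neuhauser–Pacala conjecture for $d=2$ and $R<R_0$, nor the conjecture for Model II when $Nm$ is small. The constants $R_0$ and $N_0$ are not explicit. We do not consider $d=1$ or $s<0$.

Section 2 recalls the dualities, explains the ideas and describes earlier work. Section 3 contains three general criteria. The theorems are proved in Section 4, first for $d\ge3$ and then for $d=2$.

## 2. Duality, heuristics and relation to earlier work

### 2.1. Duality

In Model II we rescale time so that $m=1$. The coefficient $N^{-1}$ in (2) then becomes
$$\gamma=1/(Nm).$$
We keep the letter $s$ for the rescaled selection coefficient.

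In either model, put $x_i=1-2p_i$. In the symmetric cases there is a finite particle system $\xi$, which we call *the annihilating dual*, such that

$$\mathbb E\prod_ix_i(t)^{\xi_i(0)}=\mathbb E\prod_ix_i(0)^{\xi_i(t)}.\tag{3}$$

For Model II with $\mu=2$, it is the process of Definition 1.4 with jump rate $1$, branching rate $b=s/2$ and annihilation rate $\gamma$ ([2], Lemma 2.1).

The Neuhauser–Pacala model has the following graphical construction [17, 19]. At rate $\alpha$, a site $i$ copies a random neighbor. At rate $(1-\alpha)/2$, it picks two neighbors $j,k$ independently, and $x_i$ is replaced by $x_ix_jx_k$. Reading this construction backward in time gives the dual. Each particle jumps at rate $\alpha$, and at rate $(1-\alpha)/2$ it places offspring on two independently chosen neighbors. Two particles on the same site annihilate immediately.

### 2.2. Heuristics

The number of dual particles is a poor Lyapunov function, because it falls rapidly in crowded regions. The Newtonian capacity of the occupied set behaves much better. Particles inside a crowd are screened and contribute little to it. For the exposed particles, we shall find that the loss from annihilation is almost exactly balanced by the gain from spreading out. The remainder is small enough for branching to overcome it when $\alpha\le1/2$.

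For $\alpha\ge1/2$, and for Model II, we bound each type from below by a process whose dual particles coalesce and die. For a suitable capacity of that dual, motion and coalescence together cause no loss at all. Only the ratio of the death rate to the branching rate then matters, and this ratio does not depend on the strength of selection.

In the plane there is no such capacity. When $b$ is small, most branching events are soon undone by annihilation. However, the probability that all three particles survive decays only logarithmically in time. Those that do survive become so widely separated that they rarely interact again on the relevant time scale. The dual therefore resembles branching Brownian motion. We prove this *uniformly* for all ranges $R$ and all bounded $\gamma$. This uniformity lets us join the regime of weak selection to the mean field regime without leaving a gap.

### 2.3. Relation to earlier work

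*Known parameter regions.* Neuhauser and Pacala [17] proved coexistence for $\alpha$ near $0$. Coexistence for $\alpha$ near $1$ is due to Cox and Perkins [7] for $d\ge3$, and to Cox, Merle and Perkins [6] for $d=2$ and a fixed kernel. Theorem 1.3(3) is the analogue of the latter result for Model II. The theory near the voter model is developed further in [5, 8, 9]. Sturm and Swart [19] proved that coexistence implies uniqueness of the translation invariant coexisting equilibrium, and asked whether coexistence is monotone in $\alpha$. For Model II, coexistence for large $s$ is Theorem 1.4 of [2].

*Methods.* Comparing a nonlinear voter model with a process of contact type goes back to Cox and Durrett [4]. Proposition 4.1 is a variational relative of the second moment method of Holley and Liggett [14] and Griffeath [13]. Pruned duals were approximated by branching Brownian motion in [11, 5], and in the plane by Etheridge, Freeman, Penington and Straulino [12]. The comparison with oriented percolation follows [10].

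## 3. Three criteria

LEMMA 3.1. *Start either model from a translation invariant law. Suppose that there are $t>0$ and a closed set $\mathcal G$ of configurations, containing neither $\mathbf 0$ nor $\mathbf 1$, such that $\liminf_k\mathbb P[p(kt)\in\mathcal G]>0$. Then there is coexistence.*

PROOF. The process is Feller on a compact space. Hence a limit point of the Cesàro averages of the laws of $p(kt)$ is invariant under translations and under the evolution for time $t$. It gives positive mass to $\mathcal G$. Removing its atoms at $\mathbf 0$ and $\mathbf 1$ and renormalizing preserves both invariances.

Now average the evolution of this law over the time interval $[0,t]$. The result is stationary. It gives no mass to the traps, because their mass is nondecreasing in time and vanishes at time $t$. □

LEMMA 3.2. *Let $\mathcal C\ge0$ be a function of a nonexplosive Markov chain, and let $K<\infty$. Suppose that in every state, each possible transition $\omega$, of rate $\lambda_\omega$, changes $\mathcal C$ by at least $D_\omega$, where*
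$$|D_\omega|\le K,\qquad\sum_\omega\lambda_\omega D_\omega^2\le K\sum_\omega\lambda_\omega D_\omega .$$
*Then $e^{-\theta\mathcal C}$ is a supermartingale for $0<\theta\le1/K$.*

PROOF. Since $e^{-z}\le1-z+z^2$ for $|z|\le1$, we have $\sum_\omega\lambda_\omega(e^{-\theta D_\omega}-1)\le0$. □

For the third criterion, let $d=2$. Fix integers $K,L\ge1$, a time $t_*>0$ and a set $\mathcal G$ of configurations. A configuration is *good at* $z\in\mathbb Z$ if its translate by $-zL\mathbf e_1$ belongs to $\mathcal G$. By *the noise* we mean the Brownian motions in (2), or the Poisson marks of the graphical construction.

LEMMA 3.3. *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that for every initial state that is good at $0$, there is an event that*

- *is determined by the noise in $[-KL,KL]^2\times[0,t_*]$,*
- *has probability at least $1-\varepsilon_0^{2K+1}$, and*
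- *implies that $p(t_*)$ is good at $-1$ and at $1$.*

*If $p(0)$ is good everywhere, then $\liminf_k\mathbb P[p(2kt_*)\in\mathcal G]\ge19/20$.*

PROOF. For $z+k$ even, call $(z,k)$ closed if $p(kt_*)$ is good at $z$ but the corresponding translated event fails. Any set of $j$ such points has a subset of size at least $j/(2K+1)$ in which points of the same row are more than $2K$ apart. Conditioning row by row, all $j$ points are closed with probability at most $\varepsilon_0^j$.

By Durrett's theorem on dependent oriented percolation ([10]; see also [2], Theorem 3.6), if $\varepsilon_0$ is small then the probability that an open path joins row $0$ to $(0,2k)$ has lower limit at least $19/20$. Goodness propagates along open paths. □

## 4. Proofs

### 4.1. Dimensions three and higher

We use the identities $\Delta G=-\delta_0$ and $(q*G)(0)=(q*q*G)(0)=G_0-1$.

#### 4.1.1. A capacity for coalescing particles

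Consider finitely many particles, each of which dies at rate $\delta>0$ and otherwise follows one of two sets of rules.

**(I)** Each particle jumps according to $q$ at rate $1$. At rate $\beta$, it is replaced by two particles on its own site. Each pair sharing a site coalesces at rate $\gamma$.

**(II)** Each particle jumps according to $q$ at rate $v\ge0$. At rate $\beta$, it is replaced by two particles with independent displacements of law $q$. Particles sharing a site coalesce immediately.

Let $Z,Z'$ be the displacements of the two offspring, so that $Z=Z'=0$ in case (I). Define
$$h=\frac{G}{G_0+2/\gamma}\ \text{ in case (I)},\qquad h=\frac G{G_0}\ \text{ in case (II)},\qquad r=\mathbb E\,h(Z-Z').$$
Then
$$\frac{1-r}{1+r}=\frac1{1+\gamma G_0}\ \text{ in case (I)},\qquad\frac{1-r}{1+r}=\frac1{2G_0-1}\ \text{ in case (II)}.\tag{4}$$

For a configuration $\chi$ of $|\chi|$ particles at positions $(y_a)$, set
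$$V(w)=2\sum_aw_a-\sum_aw_a^2-\sum_{a\ne a'}w_aw_{a'}h(y_a-y_{a'}),\qquad\mathcal C(\chi)=\max_{w\ge0}V(w),$$
where the last sum is over ordered pairs. We have $\mathcal C(\emptyset)=0$, and $1\le\mathcal C(\chi)\le|\chi|$ otherwise. Since $h$ vanishes at infinity, widely spaced sets have arbitrarily large $\mathcal C$.

PROPOSITION 4.1. *If $\delta/\beta<(1-r)/(1+r)$, then $e^{-\theta\mathcal C(\chi_t)}$ is a supermartingale for all small $\theta>0$.*

PROOF. Fix $\chi$ and a maximizer $w$. Put $\phi_a(y)=\sum_{a'\ne a}w_{a'}h(y-y_{a'})$. If $w_a>0$, then $\partial V/\partial w_a=0$, that is,
$$\phi_a(y_a)=1-w_a.\tag{5}$$
For each transition we specify weights on the new configuration, and let $D$ be the resulting change in $V$. This is a lower bound for the change in $\mathcal C$.

*Jumps and coalescence.* Particles keep their weights when they jump, and weights are added upon coalescence. In case (I), an unordered pair $\{a,a'\}$ at displacement $y$ contributes
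$$-2w_aw_{a'}\big[2\Delta h(y)+\gamma(1-h(0))\mathbf 1_{y=0}\big]=0$$
to $\sum\lambda D$. In case (II), merging particles on the same site leaves $V$ unchanged, because $h(0)=1$. The pair therefore contributes $-4vw_aw_{a'}\Delta h(y)$, which vanishes because $y\ne0$.

*Death.* By (5), removing $a$ gives $D=-w_a^2$.

*Branching.* Remove $a$, and give each offspring the weight $u=w_a/(1+r)$. Then
$$D=-w_a^2+2u\big[2-\phi_a(y_a+Z)-\phi_a(y_a+Z')\big]-2u^2\big[1+h(Z-Z')\big].$$
We have $\mathbb E\phi_a(y_a+Z)=\phi_a(y_a)$. This is trivial in case (I), and holds in case (II) because no other particle is at $y_a$. Hence
$$\mathbb ED=-w_a^2+4uw_a-2u^2(1+r)=\frac{1-r}{1+r}\,w_a^2 .$$

Altogether,
$$\sum\lambda D=\Big(\beta\,\frac{1-r}{1+r}-\delta\Big)\sum_aw_a^2 .$$

It remains to bound the squares. If $w_a>0$, then (5) gives $w_a\le1$, and shows that the other weights on the site $y_a$ sum to at most $1/h(0)$. Since $\phi_a$ is nonnegative and superharmonic, it also gives $\phi_a(y_a+z)\le1/q(z)$ whenever $q(z)>0$. So a jump, death or branching of $a$ has $|D|\le Cw_a$, and a coalescence in case (I) has $|D|\le2w_aw_{a'}$. Thus $D$ is bounded and $\sum\lambda D^2\le C\sum_aw_a^2$. Now apply Lemma 3.2. □

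Taking $\theta\le\log2$ and using $\mathcal C(\chi)\le|\chi|$, we obtain
$$\mathbb E\,2^{-|\chi_t|}\le e^{-\theta\mathcal C(\chi_0)}\qquad\text{for all }t\ge0.\tag{6}$$

#### 4.1.2. Comparison arguments

PROOF OF THEOREM 1.3(1). Let $\beta=s(\mu-1)$ and $\delta=s(\mu-1)^2/\mu$. For $p\in[0,1]$,
$$sp(1-p)(1-\mu p)-\big[\beta p(1-p)-\delta p\big]=s\mu\,p\,(p-1/\mu)^2\ge0.$$
Let $\zeta$ solve (2) with the selection term replaced by $\beta\zeta_i(1-\zeta_i)-\delta\zeta_i$. Start both $p$ and $\zeta$ from the constant $1/2$. By Lemma A.1, $p\ge\zeta$.

The process $\zeta$ is dual to system (I) (see [1, 18]):
$$\mathbb E\prod_i(1-\zeta_i(t))^{\chi_0(i)}=\mathbb E\prod_i(1-\zeta_i(0))^{\chi_t(i)}.\tag{7}$$
Here $\delta/\beta=1-1/\mu$. By (4), Proposition 4.1 applies if $\gamma G_0<1/(\mu-1)$. In that case, (6) gives, for every finite set $B$ and every $t$,
$$\mathbb E\prod_{i\in B}(1-p_i(t))\le e^{-\theta\mathcal C(B)}.\tag{8}$$

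The process $1-p$ solves (2) with parameters $s(\mu-1)$ and $\mu/(\mu-1)$. So if also $\gamma G_0<\mu-1$, the same bound holds for $\mathbb E\prod_{i\in B}p_i(t)$, after decreasing $\theta$ if necessary.

Choose $B$ with $e^{-\theta\mathcal C(B)}\le1/8$. At every time, with probability at least $1/2$, both products are at most $1/2$. Lemma 3.1 gives coexistence. □

PROOF OF THEOREM 1.2(1) FOR $1/2\le\alpha<1$. Let $\zeta$ be the spin system in which each site

- copies a random neighbor at rate $2\alpha-1$,
- adopts the maximum of the types of two independently chosen neighbors at rate $1-\alpha$, and
- is set to $0$ at rate $(1-\alpha)/2$.

This system is attractive. Its rate for $0\to1$ is
$$(2\alpha-1)f_1+(1-\alpha)(1-f_0^2)=f_1(f_0+\alpha f_1).$$
Its rate for $1\to0$ is
$$(2\alpha-1)f_0+(1-\alpha)\big(f_0^2+\tfrac12\big)=f_0(f_1+\alpha f_0)+\tfrac12(1-\alpha)(f_0-f_1)^2.$$
Comparing with (1), we may couple the processes so that $p\ge\zeta$ ([15], Theorem III.1.5). Start both from product measure with density $1/2$.

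Tracing ancestors in the graphical construction of $\zeta$ gives (7). Now $\chi$ is system (II) with $v=2\alpha-1$, $\beta=1-\alpha$ and $\delta=\beta/2$. By (4), Proposition 4.1 applies if $G_0<3/2$, which holds by Lemma A.2. We obtain (8), and by symmetry its analogue for the other type. Conclude as before. □

#### 4.1.3. The capacity of the annihilating dual

We identify the annihilating dual of the Neuhauser–Pacala model with its set $A_t$ of occupied sites. Recall the variational formula
$$\operatorname{Cap}(A)=\max\Big\{2\sum_iu_i-\langle u,Gu\rangle:\ u\text{ supported in }A\Big\}.$$
The maximizer is the equilibrium measure $w$ of $A$. The function $e=1-Gw$ is the probability of never visiting $A$. Thus $0\le e\le1$, and
$$e_i=0,\qquad\sum_jq(j-i)e_j=w_i\qquad(i\in A).\tag{9}$$
If $w+v$ is supported in $A'$, then expanding the quadratic form gives
$$\operatorname{Cap}(A')-\operatorname{Cap}(A)\ge D(v):=2\langle v,e\rangle-\langle v,Gv\rangle.\tag{10}$$

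PROPOSITION 4.2. *If $d\ge3$, $R\ge1$ and $0\le\alpha\le1/2$, then $e^{-\theta\operatorname{Cap}(A_t)}$ is a supermartingale for all small $\theta>0$.*

PROOF. Let $n=(2R+1)^d-1\ge26$. Write $q_{ij}=q(j-i)$ and $G_{ij}=G(j-i)$. The function $q*q*G$ is positive definite, so it is maximal at $0$. Since $G=\delta_0+q+q*q*G$, Lemma A.2 gives
$$G_{ij}\le G_0-1+1/n\le0.24\qquad(i\ne j).\tag{11}$$
Fix $A$, and let $\rho_i=\sum_{j\in A}q_{ij}$ be the proportion of occupied neighbors of $i$.

*Jumps.* Suppose that the particle at $i$ jumps to $j$. If $j\notin A$, take $v=w_i(\delta_j-\delta_i)$, so that
$$D=2w_ie_j-2w_i^2(G_0-G_{ij}).\tag{12}$$
If $j\in A$, take $v=-w_i\delta_i-w_j\delta_j$, so that
$$D=-G_0(w_i^2+w_j^2)-2G_{ij}w_iw_j .$$

By (9), the right side of (12) has mean zero when it is averaged over *all* $j$ with weights $q_{ij}$. We may therefore subtract it from $D$ for every $j$, which leaves only the terms with $j\in A$. The terms in $G_0$ then cancel by symmetry:
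$$\begin{aligned}
\sum_{i\in A}\sum_jq_{ij}D&=\sum_{i,j\in A}q_{ij}\big[2w_i^2(G_0-G_{ij})-G_0(w_i^2+w_j^2)-2G_{ij}w_iw_j\big]\\
&=-\sum_{i,j\in A}q_{ij}G_{ij}(w_i+w_j)^2\ \ge\ -0.96\sum_{i\in A}\rho_iw_i^2 .
\end{aligned}\tag{13}$$
The last step uses (11).

*Branching.* Suppose that the particle at $i$ places offspring at $j$ and $k$. Nothing changes if $j=k$. Otherwise, take $v=v_j\delta_j+v_k\delta_k$, where
$$v_j=-w_j\quad\text{if }j\in A,\qquad v_j=\frac{5w_i}{7(1-\rho_i)}\quad\text{if }j\notin A.$$
If $\rho_i=1$, then $w_i=0$ by (9), and we read all quotients by $1-\rho_i$ as zero.

For a neighbor $j$ of $i$, the first inequality in (11) gives
$$\sum_{k\ne j}q_{ik}G_{jk}=G_{ij}-G_0/n\le(1-1/n)(G_0-1).$$
Use this together with $2v_jv_k\le v_j^2+v_k^2$, and then use $2G_0-1\le7/5$ and (9). We get
$$\begin{aligned}
\sum_{j\ne k}q_{ij}q_{ik}D&\ge2\Big(1-\frac1n\Big)\sum_jq_{ij}\big[2v_je_j-(2G_0-1)v_j^2\big]\\
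&\ge2\Big(1-\frac1n\Big)\Big[\frac{5w_i^2}{7(1-\rho_i)}-\frac75\sum_{j\in A}q_{ij}w_j^2\Big].
\end{aligned}\tag{14}$$

*The total drift.* Put $S=\sum_{i\in A}w_i^2/(1-\rho_i)$. Since $\rho(1-\rho)\le1/4$,
$$\sum_{i,j\in A}q_{ij}w_j^2=\sum_{j\in A}\rho_jw_j^2\le S/4.$$
Multiply (13) by $\alpha$, and the sum of (14) over $i\in A$ by $(1-\alpha)/2$. This gives
$$\sum\lambda D\ge\Big[(1-\alpha)\frac{25}{26}\Big(\frac57-\frac7{20}\Big)-0.24\,\alpha\Big]S\ge\big[0.35(1-\alpha)-0.24\,\alpha\big]S\ge\frac1{20}\sum_{i\in A}w_i^2 .$$

Finally, $0\le w\le1$, and $1-\rho_i\ge1/n$ whenever $w_i>0$. So in every transition, $|D|$ is at most a constant times the sum of the weights of the sites involved. Hence $D$ is bounded and $\sum\lambda D^2\le C\sum_iw_i^2$. Lemma 3.2 applies. □

PROOF OF THEOREM 1.2(1) FOR $0\le\alpha\le1/2$. Start $p$ from product measure with density $1/2$, and let $A_0=\{0,\mathbf e_1\}$. By (3) and Proposition 4.2, for all $t$,
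$$\mathbb E[x_0(t)x_{\mathbf e_1}(t)]=\mathbb P[A_t=\emptyset]\le e^{-\theta\operatorname{Cap}(A_0)}<1.$$
Apply Lemma 3.1 with $\mathcal G=\{p_0\ne p_{\mathbf e_1}\}$. □

### 4.2. Dimension two

Here $d=2$, and $\mu=2$ in Model II. We argue along sequences of models, and suppress the index of the sequence. The symbol $o(1)$ refers to the limit along the sequence.

#### 4.2.1. A block criterion

Given $L\ge2$, let $B_z=\big(zL\mathbf e_1+[0,L)^2\big)\cap\mathbb Z^2$. Call a configuration good at $z$ if the average of $x$ over $B_z$ lies in $[-3/4,3/4]$.

LEMMA 4.3. *Suppose that each model in a sequence is assigned a length $L\ge2$ and a time $t_*$. Suppose that the following hold, uniformly over deterministic initial states that are good at $0$.*

(a) *For $i\in B_{\pm1}$, we have $|\mathbb Ex_i(t_*)|\le1/4+o(1)$, uniformly in $i$.*

(b) *The averages of $x(t_*)$ over $B_1$ and over $B_{-1}$ have variance $o(1)$.*

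(c) *For each $K\ge3$, the dual started from one particle in $B_{\pm1}$ leaves $\Lambda=[-KL,KL]^2$ by time $t_*$ with probability at most $\psi(K)+o(1)$. Here $\psi(K)^{1/K}\to0$ as $K\to\infty$.*

*Then all but finitely many of the models exhibit coexistence.*

PROOF. We first construct bounds $x^-_i\le x_i(t_*)\le x_i^+$ that depend only on the initial state and the noise in $\Lambda$.

In the Neuhauser–Pacala model, follow the dual backward from $(i,t_*)$ in the graphical construction. Put $x_i^\pm=x_i(t_*)$ if it stays in $\Lambda$, and $x_i^\pm=\pm1$ otherwise.

In Model II, solve the equation with $x$ frozen at $\pm1$ outside $\Lambda$, and use Lemma A.1. These solutions satisfy (3), with dual particles stopped when they leave $\Lambda$.

In both cases, $\mathbb E[x_i^+-x_i^-]\le2\psi(K)+o(1)$ for $i\in B_{\pm1}$.

By (a) and (b), with probability $1-o(1)$ the averages of $x(t_*)$ over $B_{\pm1}$ lie in $[-1/2,1/2]$. By Markov's inequality, the averages of $x^+$ and of $x^-$ over both blocks therefore lie in $[-3/4,3/4]$ with probability at least $1-16\psi(K)-o(1)$.

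Choose $K$ such that $16\psi(K)<\varepsilon_0^{2K+1}$, and apply Lemmas 3.3 and 3.1. As initial state, take $p\equiv1/2$ in Model II, and a checkerboard with random phase in the Neuhauser–Pacala model. □

We shall verify these conditions by comparing the dual with one of two branching processes in $\mathbb R^2$.

- The first is standard Brownian motion with ternary branching at rate $1$.
- In the second, each particle jumps at rate $\alpha$, and produces two displaced offspring at rate $(1-\alpha)/2$, for a fixed $\alpha<1$. All displacements are independent and uniform on $[-1,1]^2$.

LEMMA 4.4. *Start either process from one particle in $[-2,2]^2$. The following hold uniformly in the starting point.*

1. *The number of particles in $(0,1)^2$ at time $H$ tends to infinity in probability as $H\to\infty$.*
2. *For fixed $H$, the probability that some particle leaves $(-K,K)^2$ by time $H$ is at most $\psi(K)$, where $\psi(K)^{1/K}\to0$.*

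PROOF. With probability tending to $1$, at time $\sqrt H$ there are at least $e^{c\sqrt H}$ particles, all within distance $C\sqrt H$ of the origin. From each, follow one line of descent, passing to a newborn particle at each birth. These lines are independent Brownian motions, or independent centered random walks. By the local limit theorem, each is in $(0,1)^2$ at time $H$ with probability at least $c/H$. This proves part 1.

For part 2, a first moment bound gives $\psi(K)=Ce^{2H}e^{-(K-2)^2/(2H)}$ for the first process. In the second, a particle that leaves must have at least $K-2$ displacements along its ancestral line. The expected number of ancestral sequences of $j$ displacements by time $H$ is at most $H^j/j!$. □

#### 4.2.2. Random walk estimates

In this subsection and the next, we consider one of two families:

- Model II with a fixed kernel $q$ and with $\gamma\le\gamma_0$, where $\gamma_0$ is fixed. Here we put $R=1$.
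- The Neuhauser–Pacala model with arbitrary $R$ and with $\alpha>0$. Here we rescale time so that dual particles jump at rate $1$ and branch at rate $b=(1-\alpha)/(2\alpha)$.

*All constants are uniform over the family.*

Let $\sigma^2$ be the variance of one coordinate under $q$, so that $\sigma$ is comparable to $R$. Let $P_t$ be the transition function of the walk with jump rate $1$. Then
$$P_t(y)\le e^{-t}\mathbf 1_{y=0}+\frac C{R^2t}\quad(t\ge1),\qquad P_t(y)\ge\frac c{R^2t}\quad(t\ge t_0,\ |y|\le10\sigma\sqrt t).\tag{15}$$
These bounds follow from the local limit theorem. To see that it holds uniformly in $R$, add null jumps, so that steps are uniform on the full square. The coordinates of a step are then independent, with characteristic function bounded in modulus by $(1+cR^2\vartheta^2)^{-1/2}$ for $|\vartheta|\le\pi$. The usual Fourier proof is therefore uniform. So is the invariance principle, since steps are bounded by $C\sigma$.

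LEMMA 4.5. *Let $2\le\tau\le t\le t'$. Two independent walks, with arbitrary starting points, share a site at some time in $[t,t']$ with probability at most*
$$C\,\frac{\log((t'+\tau)/t)}{\log\tau}+Ce^{-t}.$$

PROOF. By (15), the expected time that they spend together during $[t,t'+\tau]$ is at most $e^{-t}+CR^{-2}\log((t'+\tau)/t)$. Given a meeting in $[t,t']$, the strong Markov property shows that this expectation is at least
$$\int_0^\tau P_{2u}(0)\,du\ge c(1+R^{-2}\log\tau).$$
Divide the first bound by the second. □

Consider the three particles present just after a branching event, and suppress further branching. Let $\pi(t)$ be the probability that no annihilation has occurred among them by time $t$. For the Neuhauser–Pacala model with fixed $R$, it is shown in [6] that $\pi(t)$ is of order $(\log t)^{-3}$. We need less than this, but we need it uniformly.

LEMMA 4.6. *There are $C,t_1<\infty$ such that, for $t\ge t_1$,*
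$$\pi(t)\ge(\log t)^{-C},\qquad\pi(t)-\pi(2t)\le\frac{C\,\pi(t)}{\log t}.$$

PROOF. For three particles in any initial position, let $u_k$ be the probability of no annihilation by time $2^k$. The Markov property at time $2^{k-1}$ and Lemma 4.5 give
$$u_k-u_{k+1}\le(C_1/k)\,u_{k-1}\qquad(k\ge2).$$
Fix $k_0\ge\max\{2,4C_1\}$. Suppose that $u_k\ge u_{k-1}/2$ for some $k\ge k_0$. Then, by induction,
$$u_{j+1}\ge(1-2C_1/j)\,u_j\ge u_j/2\qquad\text{for all }j\ge k.\tag{16}$$

If the initial mutual distances are at least $MR$, for a large constant $M$, then $u_{k_0}\ge1/2$. So (16) holds with $k=k_0$, and $u_j\ge cj^{-4C_1}$. With probability bounded below, the three particles of a branching event are in such a position at time $1$, without having annihilated. This proves the first claim.

Now take $u_k=\pi(2^k)$. By the first claim, there is a uniform $k_1$ such that $u_k\ge u_{k-1}/2$ for at least one $k\in[k_0,k_1]$. By (16), it follows that $\pi(t/2)\le4\pi(t)$ for large $t$. The Markov property at time $t/2$ and Lemma 4.5 now give the second claim. □

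#### 4.2.3. Weak selection

PROPOSITION 4.7. *Along any sequence in either family with $b\to0$ and $b>0$, all but finitely many models exhibit coexistence.*

PROOF. Put
$$\ell=\log(1/b),\quad\tau=b^{-1}e^{-2\sqrt\ell},\quad\tau'=b^{-1}e^{-\sqrt\ell},\quad T=\frac1{b\,\pi(\tau)},\quad L=\lceil\sigma\sqrt T\rceil .$$
By Lemma 4.6,
$$1\le bT\le\ell^C,\qquad\tau/\tau'=b\tau'=e^{-\sqrt\ell},\qquad\log\tau\sim\ell,\qquad\log(T/\tau)=O(\sqrt\ell).\tag{17}$$
We verify the conditions of Lemma 4.3 with $t_*=HT$. The constant $H\ge2$ will be chosen in Step 4.

*Step 1: a simplified dual.* A *line* is a particle that walks and branches at rate $b$. Each branching event starts an *episode* of length $\tau$. During the episode, the three particles walk and annihilate among themselves, but do not branch. If one particle remains at the end, it continues the line. If three remain, the line *splits* into three lines. Different lines evolve independently.

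We run this system until time $HT$. We start it either from one line, or from two lines at independent uniform points of a block. Outside its episodes, a line starts splitting episodes at rate $b\pi(\tau)=1/T$. So the number of lines is dominated by a ternary Yule process and has bounded moments. The expected number of episodes is at most $CbT$.

The *skeleton* consists of the genealogy, the times and outcomes of the episodes, and the increments of all particles while some episode is in progress. Given the skeleton, the remaining increments of the lines are those of independent random walks. Call the skeleton *regular* if:

1. there are at most $\ell^{1/8}$ lines and at most $\ell bT$ episodes;
2. the starting times of the episodes and the times $0$, $(H-1)T$, $HT$ are all at least $3\tau'$ apart;
3. during each episode, every particle stays within distance $\ell R\sqrt\tau$ of the position of its line at the start of that episode.

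The first condition fails with probability $o(1)$, by Markov's inequality. The second fails with probability $O(bT\cdot b\tau')$. The third fails with probability $O(\ell^Ce^{-c\ell^2})$. By (17), the skeleton is regular with probability $1-o(1)$.

*Step 2: coupling with the true dual.* Equip the simplified system with the branching and annihilation clocks that it ignores. It can then be coupled to agree with the true dual until one of two things happens:

- a particle of an episode branches during that episode, or
- two particles of different lines annihilate.

The first has probability at most $CbT\cdot b\tau=o(1)$.

For the second, consider the ancestral paths of two of the lines present at time $HT$. They separate either at time $0$ or at the end of a splitting episode. We distinguish three kinds of times after separation.

(i) *The first $\tau$ units of time.* On a regular skeleton, no episode starts during this period. Two initial lines meet during it with probability at most $(1+2\tau)/L^2=o(1)$. The expected number of episodes whose three particles survive for time $\tau$, but suffer an annihilation by time $2\tau$, is at most
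$$CbT\big(\pi(\tau)-\pi(2\tau)\big)\le C/\ell$$
by Lemma 4.6. These bounds cover all pairs of paths at once.

For the other two cases, condition on a regular skeleton and on the initial positions. Let $u$ be the time since separation, counted only while no episode is in progress. Put $u_1=\tau$. Let $u_2<\dots<u_{J+1}$ be the values of $u$ at the subsequent episodes and at time $HT$. Then $u_2\ge\tau'$ and $J\le\ell^C$. For $u_j<u<u_{j+1}$, the difference of the two paths is $c_j+X(u)$. Here $c_j$ is a constant, and $X$ is the difference of two independent walks.

(ii) *Later times outside episodes.* By Lemma 4.5 and (17), the paths meet at such a time with probability at most
$$\frac C{\log\tau}\sum_{j=1}^J\Big(\log\frac{u_{j+1}}{u_j}+\frac\tau{\tau'}\Big)+CJe^{-\tau}=O(\ell^{-1/2}).$$

(iii) *Times during episodes.* Particles of the two lines can meet during an episode only if the lines are within distance $2\ell R\sqrt\tau$ when it starts. By (15), this happens for some episode with probability at most
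$$CJ\big(\ell^2\tau/\tau'+e^{-\tau'}\big)=o(\ell^{-1/2}).$$

There are at most $\ell^{1/4}$ pairs of paths. Hence the coupling succeeds until time $HT$ with probability $1-o(1)$.

*Step 3: conditions (b) and (c).* The descendants of two initial lines are independent. By (3) and Step 2, the covariance of $x_i(HT)$ and $x_j(HT)$, averaged over $i,j$ in a block, is therefore $o(1)$. This is (b).

On a regular skeleton, the total duration of the episodes is at most $\ell bT\tau=o(T)$. The total displacement of a line during them is at most $\ell^2bTR\sqrt\tau=o(L)$. So, with time divided by $T$ and space by $L$, the lines converge to Brownian motion with ternary branching at rate $1$. Lemma 4.4(2) gives (c).

*Step 4: condition (a).* Start one line at $i\in B_{\pm1}$. Let $\mathcal N$ be the number of lines that are in $B_0$ at time $(H-1)T$ and do not split afterwards. Condition on a regular skeleton and on the motion up to time $(H-1)T$. The final positions of these $\mathcal N$ lines are then independent of each other and of all other lines.

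Each such position is a point within distance $o(L)$ of $B_0$, plus a walk run for a time in $[T/2,T]$. By (15), its law dominates $c$ times the uniform law on $B_0$, where $c>0$ does not depend on $H$. The initial state is good at $0$, so the conditional mean of $x(0)$ at this position has modulus at most $1-c/4$. By (3) and Step 2,
$$|\mathbb Ex_i(HT)|\le\mathbb E(1-c/4)^{\mathcal N}+o(1).\tag{18}$$

In the limiting process, each particle avoids branching during the last unit of time with probability $e^{-1}$, independently of the others. By Lemma 4.4(1), the right side of (18) is at most $1/4+o(1)$ if $H$ is large enough. □

#### 4.2.4. Selection bounded away from zero

PROPOSITION 4.8. *Along any sequence of planar Neuhauser–Pacala models with $R\to\infty$ and $\alpha\to\alpha_\infty<1$, all but finitely many exhibit coexistence.*

PROOF. Use the original time scale of (1). Take $L=R$, and let $t_*=H$ be a constant.

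Suppress annihilation in the dual. The number of particles up to time $H$ then has bounded moments, and each displacement lands on any given site with probability at most $R^{-2}$. So, starting from one or two distinct sites, the true dual agrees with this branching random walk with probability $1-o(1)$. This gives condition (b) of Lemma 4.3. With space divided by $R$, the branching random walk converges to the second process of Lemma 4.4, which gives (c).

Let $\mathcal N$ count the particles at time $H$ that were born to a parent located in $B_0$, and have neither jumped nor branched since. Given everything else, their positions are independent, and each is uniform on the neighborhood of its parent's position at its birth. That neighborhood contains all of $B_0$ except one point. So for large $R$, the mean of $x(0)$ over it has modulus at most $1-c/4$, where $c>0$ is an absolute constant. Thus the bound (18) holds for $|\mathbb Ex_i(H)|$.

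Each particle in $B_0$ at time $H-1$ contributes to $\mathcal N$ with probability bounded below, independently of the others. So (a) follows from Lemma 4.4(1) when $H$ is large. □

PROPOSITION 4.9. *Fix $q$ and $s_0>0$. If $\gamma$ is small enough, the planar Model II with $\mu=2$ exhibits coexistence for every $s\ge s_0$.*

PROOF. Let $g(p)=p(1-p)(1-2p)$. Since $e^{s_0t/2}P_t(\mathbf e_1)\to\infty$, we can choose $t_*$ and $\Lambda=[-K,K]^2$ with the following property. The solution of $\dot u=\Delta u+\tfrac12s_0u$, started from $\delta_0$ and held at zero outside $\Lambda$, satisfies $u_{\pm\mathbf e_1}(t_*)\ge2$.

Put $\kappa=e^{-s_0t_*}/8$. The solution of $\dot z=\Delta z+s_0g(z)$ with the same boundary condition, started from $\kappa\delta_0$, is at most $1/8$ up to time $t_*$. On $[0,1/8]$ we have $g(z)\ge z/2$. Hence $z_{\pm\mathbf e_1}(t_*)\ge2\kappa$.

Let $\zeta$ solve this finite system with the noise $\sqrt{\gamma\zeta_i(1-\zeta_i)}\,dW_i$ added. As $\gamma\to0$, it converges to $z$ in probability, uniformly on $[0,t_*]$. So, with probability tending to $1$,
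$$\max_{i,\ t\le t_*}\zeta_i(t)<1/2\qquad\text{and}\qquad\zeta_{\pm\mathbf e_1}(t_*)\ge\kappa .$$
This event does not depend on $s$. On it, $\zeta$ coincides with the solution whose selection term is $\min\{s_0g,sg\}$. By Lemma A.1, that solution lies below $p$ whenever $p_0(0)\ge\kappa$.

Thus, for small $\gamma$ and all $s\ge s_0$, Lemma 3.3 applies with $L=1$ and $\mathcal G=\{p_0\ge\kappa\}$. Starting from $p\equiv1/2$, and using the symmetry between the types, we get
$$\liminf_k\mathbb P[\kappa\le p_0(2kt_*)\le1-\kappa]\ge9/10 .$$
Now apply Lemma 3.1. □

### 4.3. Completion of the proofs

PROOF OF THEOREM 1.2(2). If the statement were false, there would be a sequence of models without coexistence in which $R\to\infty$, $\alpha<1$ and $\alpha$ converges. This contradicts Proposition 4.7 if the limit is $1$, and Proposition 4.8 otherwise. □

PROOF OF THEOREM 1.3(2) AND (3). Proposition 4.7, with $\gamma_0=1$, gives an $s_0>0$ such that there is coexistence whenever $\gamma\le1$ and $0<s\le s_0$. Proposition 4.9 covers all $s\ge s_0$ once $\gamma$ is small. This proves part 2. Part 3 is Proposition 4.7 with $\gamma$ fixed. □

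PROOF OF THE LAST ASSERTIONS OF THEOREM 1.2. We use Lemma 1 and Theorem 3(a) of [19]. They state that, for $\alpha<1$, coexistence implies uniqueness of the law in Definition 1.1. They also give the asserted convergence if, in addition, $\alpha>0$ and the dual is not *stable*. Stability means that the one-particle state is positive recurrent for the dual modulo translations. So it suffices to exclude stability when $d\ge3$.

Let $\alpha\le1/2$. A single particle can reach a set $A$ of larger capacity. By Proposition 4.2, the probability of returning from $A$ to a single particle is at most $e^{-\theta(\operatorname{Cap}(A)-\operatorname{Cap}(\{0\}))}<1$.

Let $\alpha\ge1/2$, and start $p$ from product measure with density $u>0$. By (3), (7) and the comparison $p\ge\zeta$ of Section 4.1.2,
$$\tfrac12\big(1-\mathbb E(1-2u)^{|A_t|}\big)=\mathbb Ep_0(t)\ge1-\mathbb E(1-u)^{|\chi_t|},$$
where both duals start from one particle. The system $\chi$ survives with probability at least $1-e^{-\theta}$. On that event $|\chi_t|\to\infty$, because from any bounded number of particles the chance of extinction is bounded below. So the right side has lower limit at least $1-e^{-\theta}$, for every $u>0$. Stability would make $|A_t|$ tight, and then the left side would tend to zero as $u\to0$, uniformly in $t$. This is a contradiction. □

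PROOF OF COROLLARY 1.5. Let $\nu$ be the stationary law given by Theorem 1.3 with $\mu=2$ and $s=2b$. Since $\nu$ is not concentrated on the traps, $\int x_0x_j\,d\nu<1$ for some $j$. For the dual started from $\delta_0+\delta_j$, (3) gives
$$\int x_0x_j\,d\nu\ge1-2\,\mathbb P[\xi(t)\ne0]\qquad\text{for all }t.$$
So this configuration survives with positive probability. It can be reached from any nonempty even configuration, which proves part 1.

For part 2, start the dual from $2\delta_0$. By (3), for all $t$,
$$4\,\mathbb E\big[p_0(t)(1-p_0(t))\big]=1-\mathbb Ex_0(t)^2\ge\big(1-(1-2\varepsilon)^2\big)\,\mathbb P[\xi\text{ survives}]>0 .$$
The claim follows for small enough $\kappa$. □

## APPENDIX

LEMMA A.1 (Comparison). *Let $\zeta$ and $p$ be $[0,1]^{\mathbb Z^d}$-valued solutions of (2), driven by the same Brownian motions, with the selection terms replaced by Lipschitz functions $g_1\le g_2$ respectively. If $\zeta(0)\le p(0)$, then almost surely $\zeta(t)\le p(t)$ for all $t$. This remains true if, outside some set of sites, $\zeta$ is frozen at $0$ or $p$ is frozen at $1$.*

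PROOF. The diffusion coefficient is Hölder continuous with exponent $1/2$. By the Yamada–Watanabe argument, $\zeta_i-p_i$ therefore has no local time at zero. Put $U(t)=\sup_i\mathbb E(\zeta_i(t)-p_i(t))^+$, to which frozen sites contribute nothing. Tanaka's formula gives $U(t)\le C\int_0^tU(u)\,du$. Hence $U=0$. □

LEMMA A.2. *If $d\ge3$ and $q$ is uniform on $\{j:0<\|j\|_\infty\le R\}$, then $G_0<6/5$.*

PROOF. Let $M=(2R+1)^d\ge27$. Let $u_k$ be the probability that a sum of $k$ independent uniform variables on $\{-R,\dots,R\}$ equals zero. Adding null jumps to the walk gives
$$G_0=(1-1/M)\sum_{k\ge0}u_k^d .$$
We have $u_0=1$ and $u_1^d=u_2^d=1/M$. For $k\ge3$, the theorem of Mattner and Roos [16] gives
$$u_k<\Big(\frac6{\pi((2R+1)^2-1)k}\Big)^{1/2}\le\Big(\frac3{4\pi k}\Big)^{1/2}.$$
By convexity, $\sum_{k\ge3}k^{-3/2}\le\int_{5/2}^\infty y^{-3/2}dy<1.27$. Also $(3/(4\pi))^{3/2}<0.117$. Therefore
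$$G_0<1+\frac1{27}+0.117\times1.27<1.19 .\qquad\square$$
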